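\documentclass[a4paper,11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{mainthm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ab}{\mathbf{a}}
\newcommand{\kb}{\mathbf{k}}
\newcommand{\mb}{\mathbf{m}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\uo}{u^{\mathrm{out}}_{\ab}}
\newcommand{\jp}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\smallskip\noindent\emph{Step #1.}}

\begin{document}

\title{Dynamics of spots for reaction-diffusion systems on surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Gierer--Meinhardt, Gray--Scott and Schnakenberg systems on a compact surface, such as a planar domain with Neumann conditions. The activator has diffusivity $\eps^2$ and the second species has diffusivity of order one. For small $\eps$ the activator concentrates in spots, which interact at long range. Matched asymptotic expansions predict that the spots move according to a differential-algebraic system built from a Green function.

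We prove this law of motion for any number of spots, for all positive times and to all orders in $1/|\log\eps|$. At leading order, the spots follow the gradient flow of a renormalized energy. For the Gierer--Meinhardt system the result is unconditional. For the other two systems it requires the profile of a single spot to be spectrally stable with positive mobility, which we verify for source strengths below a universal constant.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main Result}

Spots are among the most familiar patterns produced by reaction and diffusion. They are small regions where an autocatalytic species, the activator, accumulates, and they occur in chemical reactors and in models of morphogenesis and of dryland vegetation. Once formed, they behave like particles that feel each other and the geometry of the medium.

To describe the problem, let $M$ be a compact, connected, smooth Riemannian surface with area $|M|$ and distance $d$. If $\partial M\ne\emptyset$, all equations on $M$ carry homogeneous Neumann conditions. We fix $N\ge1$, $\tau>0$ and $\mu\ge0$, we set $L:=|\log\eps|$, and we consider
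\begin{equation}\label{rd}
\begin{cases}
\partial_t v=\eps^2\Delta v-v+f(u)v^2,\\
\tau\partial_t u=\Delta u-\mu u+A_\eps-\eps^{-2}h(u)v^2 .
\end{cases}
\end{equation}
Let $w$ be the positive, radial, decaying solution of $\Delta w-w+w^2=0$ in $\R^2$, and let $\beta:=\frac1{2\pi}\int w^2$. We treat two cases.
\begin{itemize}
\item[(GM)] $f(u)=1/u$, $h(u)=-\kappa$ with $\kappa:=1/(\beta L)$, $A_\eps=0$ and $\mu>0$.
\item[(GS)] $f(u)=h(u)=u$ and $A_\eps=A+\mu\sigma L$, with $A\in C^\infty(M)$ and $\sigma>0$. If $\mu=0$, we require $\int_MA=2\pi N\sigma$.
\end{itemize}
Case (GM) is the Gierer--Meinhardt system. The value of $\kappa$ is only a normalization, since it can be changed by multiplying $(v,u)$ by a constant. In case (GS), the choice $\mu>0$, $A=0$ gives the Gray--Scott system in the regime of \cite{CW}, and $\mu=0$ gives the Schnakenberg system.

Let $G$ be the Green function defined by
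\[
(\mu-\Delta)G(\cdot,a)=\delta_a-|M|^{-1},\qquad \int_MG(\cdot,a)=0.
\]
Let $H:=G+\frac1{2\pi}\log d$ be its regular part, $\rho(a):=H(a,a)$ and $\Psi(x):=\int_MG(x,\cdot)A$. On the set $\mathcal A$ of $N$-tuples $\ab=(a_1,\dots,a_N)$ of distinct interior points, we define
\begin{equation}\label{W}
W(\ab):=2\pi\sigma\sum_{i<j}G(a_i,a_j)+\pi\sigma\sum_j\rho(a_j)-\sum_j\Psi(a_j),
\end{equation}
with $\sigma:=1$ and $A:=0$ in case (GM). We call $W$ the renormalized energy, after its analogue for vortices \cite{BBH}. In planar domains, the existence and linear stability of stationary spots near nondegenerate critical points of such functions were analysed by Wei \& Winter, see \cite{WW1,WW2}.

Our subject is the motion of the spots. Its formal theory is due to Kolokolnikov \& Ward \cite{KW} for one Gierer--Meinhardt spike, to Kolokolnikov, Ward \& Wei \cite{KWW} for the Schnakenberg system, and to Chen \& Ward \cite{CW} for the Gray--Scott system. It was carried over to curved surfaces by Trinh \& Ward \cite{TW} and Tzou \& Tzou \cite{TT}; see \cite{Ward} for a survey. According to this theory, a spot is described at scale $\eps$ by a \emph{core}, that is, a radial solution with rapidly decreasing $V\not\equiv0$ of
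\begin{equation}\label{core}
\Delta V-V+f(U)V^2=0,\qquad \Delta U=h(U)V^2\qquad\text{in }\R^2 .
\end{equation}
At infinity $U=S\log|y|+\chi+o(1)$, and $S$ is the \emph{strength} of the core. The \emph{mobility} of the core is the number $\gamma$ for which the problem
\begin{equation}\label{corr}
\begin{cases}
\Delta\Phi-\Phi+2f(U)V\Phi+f'(U)V^2(y+Z)=-\gamma\nabla V,\\
\Delta Z=2h(U)V\Phi+h'(U)V^2(y+Z)
\end{cases}
\end{equation}
has a decaying solution $\Phi,Z\colon\R^2\to\R^2$. In case (GM) we have $U\to-\infty$. For this reason, in \eqref{core} and \eqref{corr} only, we replace $f$ by a fixed smooth function that equals $1/u$ for $u\ge1/4$ and is constant for $u\le0$.

Given $\ab\in\mathcal A$, one places at each $a_j$ a core $(V_j,U_j)$ with constants $S_j,\chi_j,\gamma_j$. Away from the spots, $u$ is described by
\begin{equation}\label{out}
\uo:=\bar u+\Psi-2\pi\sum_jS_jG(\cdot,a_j),
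\end{equation}
whose regular part at $a_j$ is $r_j:=\uo-S_j\log d(\cdot,a_j)$. The cores and the constant $\bar u$ are fixed by the matching conditions
\begin{equation}\label{match}
r_j(a_j)=S_jL+\chi_j\quad(1\le j\le N),\qquad \mu|M|\bar u+2\pi\sum_jS_j=\int_MA_\eps ,
\end{equation}
which we solve in Lemma~\ref{lem:match}. The predicted law of motion is
\begin{equation}\label{law}
\dot\ab=\eps^2F(\ab),\qquad F_j(\ab):=\gamma_j\nabla r_j(a_j).
\end{equation}
Through \eqref{match}, the field $F$ contains all powers of $1/L$. This matters in practice, because $1/L$ is not small for realistic values of $\eps$.

Rigorous results are much scarcer. Chen \& Kowalczyk \cite{CK} derived the motion of a single interior Gierer--Meinhardt spike when the inhibitor diffusivity is large. Ei \& Wei \cite{EW} treated spikes so far apart that their interaction is exponentially weak. For interactions of order one, the so-called semi-strong regime, the dynamics of pulses on the line was established by Doelman, Kaper \& Promislow \cite{DKP} and Bellsky, Doelman, Kaper \& Promislow \cite{BDKP}. To our knowledge, \eqref{law} had not been proved in two dimensions for any $N\ge2$, nor for a single spot in case (GS).

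We say that an operator on $L^2(\R^2)$ is \emph{stable} if its only spectrum in $\{\operatorname{Re}\lambda\ge0\}$ is an isolated eigenvalue $0$ of algebraic multiplicity two. In case (GS), a core is called stable if this holds for
\begin{equation}\label{Lgs}
\phi\mapsto\Delta\phi-\phi+2UV\phi+V^2T\phi,
\end{equation}
where $\psi=T\phi$ is the solution of $\Delta\psi=2UV\phi+V^2\psi$ with $\nabla\psi\in L^2$. The multiplicity two accounts for translations. In case (GS) we assume:
\begin{itemize}
\item[(H)] there is a stable core of strength $\sigma$, and its mobility $\gamma_0$ is positive.
\end{itemize}
We set $\lambda_\eps:=2\eps^2/L$ in case (GM) and $\lambda_\eps:=\gamma_0\eps^2$ in case (GS). The distance of $(v,u)$ from a pattern with spots at $\ab$ is measured by
\[
\mathcal D(v,u;\ab):=\eps^{-1}\Big\|v-\sum_jV_j\big(d(\cdot,a_j)/\eps\big)\Big\|_{L^2(M)}+\|u-\uo\|_{L^2(M)} .
\]

\begin{mainthm}\label{thm}
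Consider either case {\rm(GM)}, or case {\rm(GS)} under hypothesis {\rm(H)}. Given $\ab^0\in\mathcal A$ and $c_0>0$, there are $\eps_0,c,C>0$ with the following property. Let $0<\eps<\eps_0$, and let $(v^0,u^0)$ be continuous initial data with
\[
\delta:=\mathcal D(v^0,u^0;\ab^0)\le L^{-3}
\]
and, in case {\rm(GM)}, $u^0\ge c_0/L$. Then the solution of \eqref{rd} is global, and there is a $C^1$ curve $\ab\colon[0,\infty)\to\{W\le W(\ab^0)+1\}$ with $\ab(0)=\ab^0$ such that, for all $t\ge0$,
\begin{equation}\label{main}
\mathcal D(v(t),u(t);\ab(t))\le C\big(E(t)+\eps\big),\qquad
\big|\dot\ab(t)-\eps^2F(\ab(t))\big|\le C\eps E(t),
\end{equation}
where
\[
E(t):=L^{1/2}(\delta+\eps)e^{-ct/L}+\eps^2L^3 .
\]
As $\eps\to0$, we have $\sup_{t\ge0}W(\ab(t))\to W(\ab^0)$, and $s\mapsto\ab(s/\lambda_\eps)$ converges locally uniformly on $[0,\infty)$ to the solution of
\begin{equation}\label{gf}
\ab'(s)=-\nabla W(\ab(s)),\qquad \ab(0)=\ab^0 .
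\end{equation}
Finally, there is a universal $\sigma_0>0$ such that {\rm(H)} holds for every $\sigma\in(0,\sigma_0)$.
\end{mainthm}

After a transient of length $O(L^2)$, the error in the velocity is $O(\eps L^4\lambda_\eps)$. Thus every logarithmic correction in \eqref{law} is justified. The sublevel sets of $W$ are compact in $\mathcal A$, so the spots never collide or reach the boundary, and no nondegeneracy of $W$ is needed. For the Schnakenberg system with constant feed on the round sphere, \eqref{gf} is the gradient flow of the logarithmic energy. The computations in \cite{KWW,CW} indicate that the cores start to split at $\sigma\approx4.3$. We do not prove (H) up to that value.

The main obstacle is that \eqref{rd} is not a gradient flow of the usual kind, and its linearization is not self-adjoint and changes as the spots move. Our proof avoids the spectral analysis of this linearization on $M$, and has three ingredients. First, we build an approximate solution with residual $O(\eps^2L)$, following the formal expansions quoted above. Second, we subtract from the error in $u$ its quasi-static response to the error in $v$. Since a disc of radius $\eps$ has capacity of order $1/L$, what remains is driven by the error in $v$ with a gain of only $L^{-1/2}$. Third, we control the error in $v$ by a single quadratic form, attached to one core in $\R^2$. The centres are defined by a feedback law, in the spirit of the phase adaptation that Kr\"uger \& Stannat \cite{KS} use for travelling fronts. The estimates then close in $L^2$, uniformly in time.

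\section{Preliminary Material}

From now on $\cK:=\{W\le W(\ab^0)+1\}$, which is compact by Lemma~\ref{lem:green}. The constants $c,C>0$ may depend on $M,N,\tau,\mu,A,\ab^0,c_0$ and on the core in (H). They do not depend on $\eps$, on $t$ or on $\ab\in\cK$. We always assume that $\eps$ is small enough.

\subsection{Functional spaces}

We write $\jp y:=(1+|y|^2)^{1/2}$, and $\jp{\cdot,\cdot}$ is the scalar product of $L^2(\R^2)$. Along a ray we have $|\zeta(r)-\zeta(s)|^2\le\log(r/s)\int_s^r|\zeta'|^2\,t\,dt$. Integrating this inequality gives, for $R\ge2$,
\begin{align}
\int_{B_R}\zeta^2&\le CR^2\log R\,\Big(\int_{B_R}|\nabla\zeta|^2+\int_{B_1}\zeta^2\Big),\label{log1}\\
\int_{B_1}\zeta^2&\le C\log R\int_{B_R}|\nabla\zeta|^2+CR^{-2}\int_{B_R}\zeta^2.\label{log2}
\end{align}
Let $X:=\{\zeta\in H^1_{\rm loc}(\R^2):\nabla\zeta\in L^2\}$, with $\|\zeta\|_X^2:=\int|\nabla\zeta|^2+\int_{B_1}\zeta^2$. This Hilbert space contains the constants, and $C_c^\infty$ is dense in it. By \eqref{log1}, multiplication by a Schwartz function is bounded from $X$ to $H^1$. If $V\not\equiv0$ is continuous and $O(\jp y^{-2})$, the Lax--Milgram lemma provides a bounded operator
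\[
\cG:=(-\Delta+V^2)^{-1}\colon X'\to X .
\]
In particular, the operator $T\phi=-\cG(2UV\phi)$ in \eqref{Lgs} is bounded from $H^{-1}$ to $X$.

\begin{lemma}\label{lem:newton}
Let $\zeta\in X$, $g:=\Delta\zeta$ and $n:=\|\jp y^4g\|_{L^2}<\infty$. Then $\int g=0$, the function $\zeta$ differs from the Newtonian potential of $g$ by a constant, and
\[
\|\zeta\|_{L^\infty}\le C(n+\|\zeta\|_X),\qquad\|\nabla\zeta\|_{L^2(|y|>R)}\le Cn/R\quad(R\ge1).
\]
\end{lemma}

\begin{proof}
By density we may test the equation with $1$, so $\int g=0$. Hence the potential of $g$ can be written as
\[
P(y)=\frac1{2\pi}\int\log\frac{|y-y'|}{|y|}\,g(y')\,dy' .
\]
The Cauchy--Schwarz inequality gives $|P|\le Cn/|y|$ for $|y|\ge1$, and clearly $|P|\le Cn$ on $B_1$. Caccioppoli's inequality on dyadic annuli gives the gradient bound for $P$. Finally, $\zeta-P$ is harmonic with finite Dirichlet integral, hence constant.
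\end{proof}

\subsection{Normal coordinates and scaled norms}

We fix a small $r_0>0$ such that, for $\ab\in\cK$, the balls $B_{3r_0}(a_j)$ are disjoint, interior and geodesically convex. On $B_{2r_0}(a_j)$ we use the coordinates $y_j:=\eps^{-1}\exp_{a_j}^{-1}(x)$, and we extend functions of $y_j$ by zero outside this ball. When $a_j$ moves, we identify $T_{a_j}M$ with $\R^2$ through a parallel orthonormal frame. In these coordinates the metric, divided by $\eps^2$, is $\delta_{ik}+O(\eps^2|y|^2)$, and
\begin{equation}\label{lap}
\eps^2\Delta=\Delta_y+O(\eps^2|y|^2)\nabla_y^2+O(\eps^2|y|)\nabla_y .
\end{equation}
If $a_j$ moves with velocity $k$ and $x$ is fixed, then $y_j$ moves with velocity
\begin{equation}\label{move}
-\eps^{-1}k+O(\eps|y_j|^2|k|).
\end{equation}

Let $\omega:=\jp{\eps^{-1}\min_jd(\cdot,a_j)}^{-2}$. We write $O(b\,\omega^\infty)$ for a function bounded by $C_nb\,\omega^n$ for every $n$. For functions on $M$ we set $(\phi,z)_0:=\eps^{-2}\int_M\phi z$ and
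\begin{gather*}
\|\phi\|_0^2:=(\phi,\phi)_0,\qquad\|\phi\|_1^2:=\int_M|\nabla\phi|^2+\|\phi\|_0^2,\qquad
\|\phi\|_{-1}:=\sup_{\|z\|_1\le1}(\phi,z)_0,\\
\|\zeta\|_*^2:=\int_M|\nabla\zeta|^2+\eps^{-2}\sum_j\int_{B_\eps(a_j)}\zeta^2 .
\end{gather*}

\begin{lemma}\label{lem:ineq}
For $\phi,z,\zeta\in H^1(M)$ we have
\begin{gather}
\|\phi^2\|_0\le C\|\phi\|_0\|\phi\|_1,\qquad\|\phi z\|_0\le C\|\phi\|_1\|z\|_1,\label{lady}\\
\|\zeta\|_{L^2}\le CL^{1/2}\|\zeta\|_*,\qquad\|\omega\zeta\|_1\le C\|\zeta\|_*,\qquad\|\zeta\|_*\le CL^{1/2}\|\zeta\|_{H^1},\label{cap}\\
\|\phi\zeta\|_0\le CL^{1/2}\|\phi\|_1\|\zeta\|_* .\label{prod}
\end{gather}
\end{lemma}

\begin{proof}
The bounds \eqref{lady} follow from Ladyzhenskaya's inequality. The first bound in \eqref{cap} follows from \eqref{log1} with $R=r_0/\eps$ and Poincar\'e's inequality on $M$. For the second, we use $|\nabla\omega|\le C\omega/\eps$, sum \eqref{log1} over dyadic radii, and use the first bound away from the spots. Next, \eqref{log2} gives, after a reflection near $\partial M$,
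\[
\eps^{-2}\int_{B_\eps(x)}\zeta^2\le CL\|\nabla\zeta\|_{L^2}^2+C\|\zeta\|_{L^2}^2\qquad\text{for all }x\in M.
\]
This proves the third bound. The right-hand side is also at most $CL\|\zeta\|_*^2$. We obtain \eqref{prod} by covering $M$ with balls of radius $\eps$ with bounded overlap, and using the embedding $H^1\subset L^4$ on each rescaled ball.
\end{proof}

\subsection{The cores}

Let $\ell$ be a smooth radial function equal to $\log|y|$ for $|y|\ge1$, and let
\[
K_w\phi:=2w\phi-2w^2\,\frac{\jp{w,\phi}}{\jp{w,w}} .
\]

\begin{lemma}\label{lem:core}
\begin{enumerate}
\item[(i)] The operator $\Delta-1+K_w$ is stable, with kernel spanned by $\partial_1w,\partial_2w$.
\item[(ii)] In case {\rm(GM)} there is a family of cores with $U(0)=\alpha$, parametrized by $(\alpha,\kappa)$ near $(1,0)$. It equals $(\alpha w,\alpha)$ for $\kappa=0$, and $\gamma=-2$ at $(1,0)$. In case {\rm(GS)}, a stable core of strength $\sigma>0$ has $V>0$ and belongs to a family parametrized by $S$ near $\sigma$.
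\item[(iii)] For these families, $V$, $U-S\ell-\chi$ and $\Phi$ are Schwartz functions, $|\nabla^nZ|\le C_n\jp y^{-1-n}$, and $\Phi$, $Z$ are radial multiples of $y$. These functions, in the corresponding seminorms, and the numbers $S,\chi,\gamma$ depend smoothly on the parameters.
\item[(iv)] Hypothesis {\rm(H)} holds for all small $\sigma>0$, with $\gamma_0=2\sigma/\beta+O(\sigma^3)$.
\end{enumerate}
\end{lemma}

Statement (i) is essentially Wei's theorem on the nonlocal eigenvalue problem \cite{Wei}. We prove the lemma in Appendix~\ref{app}.

We now fix a \emph{reference core} $(V_0,U_0)$ and an operator $K$. In case (GM) they are $(w,1)$ and $K_w$. In case (GS) they are the core in (H) and $K:=2U_0V_0+V_0^2T$, so that $\Delta T\phi=K\phi$. In both cases $\cL:=\Delta-1+K$ is stable, its kernel is spanned by $\partial_1V_0,\partial_2V_0$, and
\begin{equation}\label{Kloc}
\|\jp y^nK\phi\|_{L^2}\le C_n\|\phi\|_{L^2}\qquad\text{for every }n.
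\end{equation}
The Riesz projection onto the kernel has the form $\Pi\phi=\sum_i\jp{\phi,V_i^*}\partial_iV_0$. The functions $V_i^*\in\ker\cL^*$ are smooth by elliptic regularity, and $\Pi$ commutes with the action of $O(2)$.

\begin{lemma}\label{lem:Q}
There is a symmetric, non-negative operator $Q$, bounded from $L^2(\R^2)$ to $H^1(\R^2)$, such that $2\jp{(\cL-\Pi)\phi,Q\phi}=-\|\phi\|_{L^2}^2$ for all $\phi\in H^2$.
\end{lemma}

\begin{proof}
The operator $\cL-\Pi$ is a bounded perturbation of $\Delta$ with spectrum in $\{\operatorname{Re}\lambda<0\}$. It therefore generates an exponentially decaying analytic semigroup $P_t$, and $\|P_t^*\|_{L^2\to H^1}\le Ct^{-1/2}e^{-ct}$. We take Lyapunov's operator $Q:=\int_0^\infty P_t^*P_t\,dt$.
\end{proof}

\section{The renormalized energy and its gradient}

The function $G$ is symmetric and smooth off the diagonal. By Hadamard's construction \cite[Section 17.4]{Hor}, near the interior part of the diagonal we have $G=-\frac1{2\pi}G_1\log d+G_2$, with $G_1,G_2$ smooth and $G_1=1+O(d^2)$. Hence $H$ is symmetric and $C^1$ there, $\rho$ is smooth, and
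\begin{equation}\label{Hexp}
H(x,a)=\rho(a)+\tfrac12\nabla\rho(a)\cdot\exp_a^{-1}(x)+O(d^2|\log d|),
\end{equation}
locally uniformly in $a$.

\begin{lemma}\label{lem:green}
The function $W$ is smooth and its sublevel sets are compact in $\mathcal A$. If $\mu>0$, the kernel $G_\mu:=G+1/(\mu|M|)$ of $(\mu-\Delta)^{-1}$ satisfies $G_\mu\ge c>0$.
\end{lemma}

\begin{proof}
If $p_t$ is the heat kernel, then $G=\int_0^\infty e^{-\mu t}(p_t-|M|^{-1})\,dt$. Since $p_t>0$ and $p_t\to|M|^{-1}$ uniformly and exponentially fast, we get $G\ge-C$ and $G_\mu\ge c$.

Near a boundary point, take a conformal chart onto a half-disc, and let $\bar a$ be the reflection of $a$. The function $G(x,a)+\frac1{2\pi}\log(|x-a||x-\bar a|)$ satisfies the Neumann condition on the flat side. This function and its Laplacian are bounded in $L^2$ uniformly in $a$, because so is $G(\cdot,a)$. Hence it is locally bounded, and $\rho(a)=-\frac1{2\pi}\log d(a,\partial M)+O(1)$.

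Thus every term of \eqref{W} is bounded below, and $W\to+\infty$ when a point approaches $\partial M$ or two points meet in the interior.
\end{proof}

We set $b_j:=\nabla r_j(a_j)$. By \eqref{out} and \eqref{Hexp},
\begin{align}
r_j(a_j)&=\bar u+\Psi(a_j)-2\pi S_j\rho(a_j)-2\pi\sum_{i\ne j}S_iG(a_j,a_i),\notag\\
b_j&=\nabla\Psi(a_j)-\pi S_j\nabla\rho(a_j)-2\pi\sum_{i\ne j}S_i\nabla_xG(a_j,a_i).\label{b}
\end{align}

\begin{lemma}\label{lem:match}
For $\ab$ in a neighbourhood of $\cK$, the system \eqref{match} has a unique solution whose cores lie in the family of Lemma~\ref{lem:core}, near the reference core. It is smooth in $\ab$, with $\bar u=O(L)$ and $\nabla_\ab\bar u=O(1)$. The parameters of the cores differ from the reference values by $O(1/L)$ in $C^1(\cK)$, and
\begin{equation}\label{FW}
\eps^2F=-\lambda_\eps\big(\nabla W+O(1/L)\big)\qquad\text{in }C^1(\cK).
\end{equation}
In case {\rm(GM)}, $S_jL=-1+O(1/L)$ and $\uo\ge c/L$.
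\end{lemma}

\begin{proof}
We apply the implicit function theorem with $1/L$ as the small parameter.

In case (GS), write $\bar u=\bar sL$ and divide the first $N$ equations of \eqref{match} by $L$. If $\mu>0$, divide the last one by $L$ too. At $1/L=0$ the first equations read $S_j=\bar s$. The last one reads $\bar s=\sigma$ if $\mu>0$, and $\sum_jS_j=N\sigma$ if $\mu=0$. This linear system is invertible. Hence $S_j$ and $\bar s$ equal $\sigma+O(1/L)$ in $C^1(\cK)$, and \eqref{b} gives $b_j=-\nabla_{a_j}W+O(1/L)$.

In case (GM), the unknowns are $\alpha_j=U_j(0)$. We have $S_jL=-\frac1{2\pi\beta}\int V_j^2$, and the last equation of \eqref{match} gives $\uo=-2\pi\sum_jS_jG_\mu(\cdot,a_j)$. At $1/L=0$ the other equations read $\alpha_j-\alpha_j^2=0$, with the simple root $\alpha_j=1$. Hence $S_jL=-1+O(1/L)$, $\gamma_j=-2+O(1/L)$ and $Lb_j=\nabla_{a_j}W+O(1/L)$. The lower bound on $\uo$ follows from Lemma~\ref{lem:green}.
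\end{proof}

\section{Spots: the quasi-stationary case}

Let $\vartheta_j$ be a fixed smooth function of $d(\cdot,a_j)$, equal to $1$ on $B_{r_0}(a_j)$ and supported in $B_{2r_0}(a_j)$. Let $(\Phi_j,Z_j)$ solve \eqref{corr} for the core $(V_j,U_j)$. The function $I_j:=U_j-S_j\log|y|-\chi_j$ has a logarithmic singularity at $0$ and decays rapidly at infinity. We define
\begin{equation}\label{ansatz}
\begin{split}
v_\ab&:=\sum_j\vartheta_j\,(V_j+\eps b_j\cdot\Phi_j)(y_j),\\
u_\ab&:=\uo+\sum_j\vartheta_j\,(I_j+\eps b_j\cdot Z_j)(y_j).
\end{split}
\end{equation}
These functions do not depend on the frames and satisfy the boundary conditions. By Lemma~\ref{lem:core}(iii),
\begin{equation}\label{Dans}
\mathcal D(v_\ab,u_\ab;\ab)\le C\eps .
\end{equation}
Let $Dv_\ab[\kb]$ and $Du_\ab[\kb]$ be the derivatives with respect to $\ab$ in the direction $\kb=(k_1,\dots,k_N)$. The residuals of \eqref{ansatz} along the flow \eqref{law} are
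\begin{align*}
\cR_1&:=\eps^2\Delta v_\ab-v_\ab+f(u_\ab)v_\ab^2-\eps^2Dv_\ab[F],\\
\cR_2&:=\Delta u_\ab-\mu u_\ab+A_\eps-\eps^{-2}h(u_\ab)v_\ab^2-\tau\eps^2Du_\ab[F].
\end{align*}

\begin{prop}\label{prop:ansatz}
The following hold for $\ab\in\cK$.
\begin{enumerate}
\item[(i)] $v_\ab=\sum_jV_0(y_j)+O(L^{-1}\omega^\infty)$ and $\eps\nabla v_\ab=O(\omega^\infty)$. In case {\rm(GS)},
\[
|u_\ab|\le CL,\qquad u_\ab v_\ab=\sum_j(U_0V_0)(y_j)+O(L^{-1}\omega^\infty).
\]
In case {\rm(GM)},
\[
u_\ab\ge c/L,\qquad v_\ab/u_\ab=\sum_jw(y_j)+O(L^{-1}\omega^\infty).
\]
\item[(ii)] $Dv_\ab[\kb]=-\eps^{-1}\sum_jk_j\cdot\nabla V_j(y_j)+O(|\kb|\omega^\infty)$ and $\|Du_\ab[\kb]\|_{L^2}\le CL^{1/2}|\kb|$.
\item[(iii)] $\|\cR_1\|_0\le C\eps^2L$, and $|\int_M\cR_2\zeta|\le C\eps^2L\|\zeta\|_*$ for all $\zeta\in H^1(M)$.
\end{enumerate}
\end{prop}

\begin{proof}
\step{1 (Expansion near a spot)} On $B_{r_0}(a_j)$, with $y=y_j$, the matching condition and \eqref{Hexp} give
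\begin{equation}\label{inner}
\begin{split}
u_\ab&=U_j+\eps b_j\cdot Z_j+r_j-r_j(a_j)\\
&=U_j+\eps b_j\cdot(y+Z_j)+O(\eps^2L\jp y^2).
\end{split}
\end{equation}
Together with Lemmas~\ref{lem:core} and~\ref{lem:match}, this proves the statements on $v_\ab$ and those for case (GS) in (i).

In case (GM), for $|y|\le\eps^{-1/2}$ both $U_j$ and $u_\ab$ equal $1-L^{-1}\log\jp y+O(1/L)$, so they are at least $1/3$. At distance larger than $\eps^{1/2}$ from all the $a_j$, we have $u_\ab=\uo+O(\eps)\ge c/L$ and $\omega\le\eps$. This completes the proof of (i).

\step{2 (Dependence on $\ab$)} The first formula in (ii) follows from \eqref{move}, since $b_j$ and the parameters of the cores have bounded derivatives in $\ab$. For $u_\ab$, we differentiate the first line of \eqref{inner}. We have $|\nabla U_j|\le C\jp y^{-1}$. The derivative of $U_j$ in its parameter is $O(L)$ on $B_{r_0}(a_j)$, while the derivative of the parameter in $\ab$ is $O(1/L)$. The other terms have bounded derivatives, because $H$ is $C^1$. Hence $|Du_\ab[\kb]|\le C|\kb|/(\eps+d(\cdot,a_j))$ on $B_{r_0}(a_j)$. Outside these balls, $|Du_\ab[\kb]|\le C|\kb|$ by Lemma~\ref{lem:match}. This proves (ii).

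\step{3 (The residuals)} For $g\in\{f,h\}$, Taylor's formula and \eqref{inner} give
\begin{equation}\label{taylor}
\begin{split}
g(u_\ab)v_\ab^2=\sum_j\Big[g(U_j)V_j^2+\eps b_j\cdot\big(2g(U_j)V_j\Phi_j+g'(U_j)V_j^2(y+Z_j)\big)\Big](y_j)&\\
{}+O(\eps^2L\omega^\infty).&
\end{split}
\end{equation}
We need Taylor's formula only where $|y_j|\le\eps^{-1/2}$ for some $j$, and there the truncation of $f$ is inactive. Elsewhere $\omega\le\eps$, and every term is part of the remainder. By \eqref{lap}, \eqref{core} and \eqref{corr},
\[
\eps^2\Delta v_\ab-v_\ab+f(u_\ab)v_\ab^2=-\eps\sum_j\gamma_jb_j\cdot\nabla V_j(y_j)+O(\eps^2L\omega^\infty).
\]
Since $F_j=\gamma_jb_j$, statement (ii) yields $\cR_1=O(\eps^2L\omega^\infty)$.

The last equation of \eqref{match} means that $(\Delta-\mu)\uo+A_\eps=2\pi\sum_jS_j\delta_{a_j}$. By \eqref{lap} and the decay of $I_j$ and $Z_j$, on $B_{2r_0}(a_j)$ we have
\begin{align*}
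(\Delta-\mu)(\vartheta_jI_j)&=-2\pi S_j\delta_{a_j}+\eps^{-2}h(U_j)V_j^2+O\big((1+|\log|y_j||)\,\omega^\infty\big),\\
(\Delta-\mu)(\eps\vartheta_jb_j\cdot Z_j)&=\eps^{-1}b_j\cdot\Delta_yZ_j+O(\eps\jp{y_j}^{-1}).
\end{align*}
The Dirac masses cancel, and the other explicit terms cancel against \eqref{taylor} by \eqref{corr}. Using (ii) for the last term of $\cR_2$, we obtain $\cR_2=\omega\cR'+\cR''$ with $\|\cR'\|_0\le CL$ and $\|\cR''\|_{L^2}\le C\eps^2L^{1/2}$. Therefore
\[
\Big|\int_M\cR_2\zeta\Big|\le\eps^2\|\cR'\|_0\|\omega\zeta\|_0+\|\cR''\|_{L^2}\|\zeta\|_{L^2},
\]
and we conclude by \eqref{cap}.
\end{proof}

\section{Spots: the dynamical case}

Let $(v,u)$ be the solution of \eqref{rd} with data as in Theorem~\ref{thm}. It exists on a maximal interval $[0,t_{\max})$ and is smooth for $t>0$. If $t_{\max}<\infty$, then one of $v$, $u$, $f(u)$ is unbounded on this interval.

\subsection{The centres and the splitting of the error}

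Fix a smooth function $\eta_0$ equal to $1$ on $(-\infty,1/4]$ and to $0$ on $[1/2,\infty)$, and let $\eta(y):=\eta_0(L^{-1}\log|y|)$. Then $\eta=1$ for $|y|\le\eps^{-1/4}$, $\eta=0$ for $|y|\ge\eps^{-1/2}$, and
\begin{equation}\label{eta}
|\nabla\eta|\le\frac{C}{L|y|},\qquad\|\nabla\eta\|_{L^\infty}\le\eps^{1/4},\qquad\|\nabla\eta\|_{L^2}\le CL^{-1/2}.
\end{equation}
Given $\ab$, we set
\[
\phi:=v-v_\ab,\qquad\psi:=u-u_\ab,\qquad\phi_j(y):=\eta(y)\,\phi(\exp_{a_j}(\eps y)).
\]
We define $\ab(t)$ by $\ab(0)=\ab^0$ and
\begin{equation}\label{ode}
\dot\ab=\eps^2F(\ab)+\eps\mb,\qquad m_j:=-\big(\jp{\phi_j,V_1^*},\jp{\phi_j,V_2^*}\big).
\end{equation}
Thus $m_j\cdot\nabla V_0=-\Pi\phi_j$ and $|\mb|\le C\|\phi\|_0$. The vector $m_j\in T_{a_j}M$ does not depend on the frame. Written as an integral over $M$, it is continuous in $t$ and smooth in $\ab$. Hence \eqref{ode} has a unique local $C^1$ solution.

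We split $\psi=\xi+\zeta$, where $\xi$ is the quasi-static response to $\phi$, and we introduce a dissipation $\Theta\ge0$ and a weight $\Lambda$. In case (GS),
\[
\xi:=\sum_j(\eta\,T\phi_j)(y_j),\qquad\Theta^2:=\int_M(|\nabla\zeta|^2+\mu\zeta^2)+\|v\zeta\|_0^2,\qquad\Lambda:=1,
\]
where $T$ is the operator of the reference core. In case (GM),
\[
\xi:=2\kappa\eps^{-2}(\mu-\Delta)^{-1}(v_\ab\phi),\qquad\Theta^2:=L\int_M(|\nabla\zeta|^2+\mu\zeta^2),\qquad\Lambda:=L.
\]
In both cases
\begin{equation}\label{xi}
\|\xi\|_{L^\infty}\le C\|\phi\|_0 .
\end{equation}
For (GS) this follows from Lemma~\ref{lem:newton} and \eqref{Kloc}. For (GM) it follows from $v_\ab=O(\omega^\infty)$ and the bound $G_\mu(x,x')\le C(L+\log^+(\eps/d(x,x')))$, valid for $x'$ in the support of $v_\ab$.

Let $t^*\le t_{\max}$ be the largest time such that, on $[0,t^*)$,
\begin{equation}\label{boot}
W(\ab(t))<W(\ab^0)+1,\qquad\|\phi\|_0+\|\zeta\|_{L^2}<L^{-2}.
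\end{equation}
By \eqref{Dans} and \eqref{xi}, we have $\|\phi\|_0+\|\zeta\|_{L^2}\le C(\delta+\eps)$ at $t=0$. Hence $t^*>0$. Until Section~\ref{sec:proof} we work on $(0,t^*)$, where $|\dot\ab|/\eps\le CL^{-2}$. With $\cN:=f(u)v^2-f(u_\ab)v_\ab^2$, the errors satisfy
\begin{align}
\partial_t\phi&=\eps^2\Delta\phi-\phi+\cN-\eps Dv_\ab[\mb]+\cR_1,\label{phi}\\
\tau\partial_t\psi&=\Delta\psi-\mu\psi-\eps^{-2}\big(h(u)v^2-h(u_\ab)v_\ab^2\big)-\tau\eps Du_\ab[\mb]+\cR_2.\label{psi}
\end{align}

\begin{lemma}\label{lem:N}
We have $\|\zeta\|_*\le C\Theta$. Moreover, $\cN=\cN_0+\cN_1+q$, where $\cN_0:=\sum_j(\eta K\phi_j)(y_j)$, $\|\cN_1\|_0\le CL^{-1}\|\phi\|_1$ and
\begin{equation}\label{q}
\|q\|_{-1}\le C\Theta(1+\|\phi\|_1+L\Theta),\qquad|(q,\phi)_0|\le C\Theta(\|\phi\|_1+\Theta).
\end{equation}
In case {\rm(GS)}, $q=v^2\zeta$ and $|(\cN_1,\zeta)_0|\le CL^{-1/2}\|\phi\|_1\Theta$.
\end{lemma}

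\begin{proof}
\step{1 (Case (GS))} Since $V_0>0$ and $\|\phi\|_0$ is small, $v\ge c$ on at least half of each ball $B_\eps(a_j)$. Poincar\'e's inequality on these balls gives $\|\zeta\|_*\le C\Theta$. We have $\cN=\cN_0+\cN'+\cN''+v^2\zeta$, with
\[
\cN':=v_\ab^2\xi+2u_\ab v_\ab\phi-\cN_0+2v_\ab\phi\xi,\qquad\cN'':=(u_\ab+\xi)\phi^2 .
\]
Proposition~\ref{prop:ansatz}(i), the definition of $K$, \eqref{xi} and \eqref{boot} give $\|\omega^{-1}\cN'\|_0\le CL^{-1}\|\phi\|_0$. Here we used that $\omega\le\eps^{1/2}$ wherever $\eta(y_j)\ne1$ in $B_{2r_0}(a_j)$. By \eqref{cap}, $|(\cN',\zeta)_0|\le CL^{-1}\|\phi\|_0\Theta$. By \eqref{lady} and \eqref{prod},
\[
\|\cN''\|_0\le CL\|\phi\|_0\|\phi\|_1,\qquad|(\cN'',\zeta)_0|\le CL\|\phi\|_0\|\phi\zeta\|_0\le CL^{3/2}\|\phi\|_0\|\phi\|_1\Theta .
\]
As $\|\phi\|_0<L^{-2}$, the function $\cN_1:=\cN'+\cN''$ satisfies the required bounds.

Finally, $|(v^2\zeta,z)_0|\le\Theta\|vz\|_0$. By \eqref{lady}, we have $\|vz\|_0\le C(1+\|\phi\|_1)\|z\|_1$ and $\|v\phi\|_0\le C\|\phi\|_1$. This proves \eqref{q}.

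\step{2 (Case (GM))} The bound $\|\zeta\|_*\le C\Theta$ follows from \eqref{cap}. We claim that
\begin{equation}\label{lower}
u\ge c/L\qquad\text{on }M\times[0,t^*).
\end{equation}
For $t\le2$ this follows from $u^0\ge c_0/L$ and the comparison principle. For $t>2$, the heat kernel is bounded below at times in $[1/\tau,2/\tau]$, so Duhamel's formula gives $u(t)\ge c\kappa\int_{t-2}^{t-1}\|v\|_0^2$. Since $\|v\|_0\ge\|v_\ab\|_0-\|\phi\|_0\ge c$, the claim follows.

With $p:=v_\ab/u_\ab$ we have the identity
\begin{equation}\label{square}
\cN=2p\phi-p^2\xi-p^2\zeta+(\phi-p\psi)^2/u .
\end{equation}
Let $x\in B_{r_0}(a_j)$ have coordinate $y$. If $x'\in B_{2r_0}(a_j)$ has coordinate $y'$, then $G_\mu(x,x')=\frac1{2\pi}(L-\log|y-y'|)+O(1)$. On the rest of the support of $v_\ab$, $G_\mu(x,\cdot)=O(1)$. Since $\kappa L/(2\pi)=1/\jp{w,w}$, we find
\[
\xi(x)=2\,\frac{\jp{w,\phi_j}}{\jp{w,w}}+O\big(L^{-1}\log(2+|y|)\,\|\phi\|_0\big).
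\]
Together with \eqref{xi} and Proposition~\ref{prop:ansatz}(i), this gives
\[
\|2p\phi-p^2\xi-\cN_0\|_0\le CL^{-1}\|\phi\|_0 .
\]
By \eqref{lower}, the last term of \eqref{square} is the sum of two functions bounded by $CL(\phi-p\xi)^2$ and $CL(\omega\zeta)^2$ respectively. By \eqref{lady} and \eqref{xi}, the first has $\|\cdot\|_0$-norm at most $CL\|\phi\|_0\|\phi\|_1\le CL^{-1}\|\phi\|_1$, and we include it in $\cN_1$. We let $q$ be the second minus $p^2\zeta$. Then $\|q\|_0\le C(\Theta+L\Theta^2)$ by \eqref{lady} and \eqref{cap}, and \eqref{q} follows from \eqref{boot}.
\end{proof}

\subsection{Energy estimates}

The first estimate shows that the error in $v$ is damped at a rate of order one, up to a forcing by $\Theta$.

\begin{prop}\label{prop:act}
There are constants $C_1,C_2>0$ such that $\cE_1:=\frac12\|\phi\|_0^2+C_1\sum_j\jp{Q\phi_j,\phi_j}$ satisfies
\begin{equation}\label{E1}
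\frac{d}{dt}\cE_1+\frac12\|\phi\|_1^2\le C_2\Theta^2+C\eps^4L^2 .
\end{equation}
Moreover, $J:=\|\phi\|_0+\|\partial_t\phi\|_{-1}+\sum_j\|\partial_t\phi_j\|_{H^{-1}}$ satisfies
\begin{equation}\label{J}
J\,\|\zeta\|_{L^2}\le C\big(\|\phi\|_1+\Theta+\eps^2L\big)\big(\|\zeta\|_{L^2}+L^{-1}\Theta\big).
\end{equation}
\end{prop}

\begin{proof}
\step{1 (Localization)} By Proposition~\ref{prop:ansatz}(ii), Lemma~\ref{lem:match} and the choice of $\mb$,
\[
-\eps Dv_\ab[\mb]=-\sum_j(\eta\Pi\phi_j)(y_j)+O(L^{-1}\|\phi\|_0\,\omega^\infty).
\]
Hence \eqref{phi}, Lemma~\ref{lem:N} and Proposition~\ref{prop:ansatz}(iii) give
\begin{equation}\label{glob}
\partial_t\phi=\eps^2\Delta\phi-\phi+\sum_j\big(\eta(K-\Pi)\phi_j\big)(y_j)+q+g,
\end{equation}
with $\|g\|_0\le C(L^{-1}\|\phi\|_1+\eps^2L)$. We write \eqref{glob} in the moving coordinates $y_j$ and multiply it by $\eta$. This creates three errors.
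\begin{itemize}
\item The motion of the coordinates contributes a term with $L^2$-norm at most $C\eps^{-1}|\dot\ab|\,\|\phi\|_1\le CL^{-2}\|\phi\|_1$.
\item By \eqref{eta} and the expansion of the metric, the difference $\eta\,\eps^2\Delta\phi-\Delta_y\phi_j$ has $H^{-1}$-norm at most $C\eps^{1/4}\|\phi\|_1$.
\item By \eqref{Kloc}, $(1-\eta^2)(K-\Pi)\phi_j$ has $L^2$-norm at most $C\eps\|\phi\|_0$.
\end{itemize}
Therefore
\begin{equation}\label{loc}
\partial_t\phi_j=(\cL-\Pi)\phi_j+\eta q+g_j,\qquad\|g_j\|_{H^{-1}}\le C(L^{-1}\|\phi\|_1+\eps^2L),
\end{equation}
and $\|\eta q\|_{H^{-1}}\le C\|q\|_{-1}$. From \eqref{glob}, \eqref{loc} and \eqref{q} we get
\[
J\le C(\|\phi\|_1+\Theta+\eps^2L)+C\Theta(\|\phi\|_1+L\Theta).
\]
We multiply by $\|\zeta\|_{L^2}$ and use $\|\zeta\|_{L^2}<L^{-2}$ in the second term. This gives \eqref{J}.

\step{2 (The energy)} Let
\[
\mathcal B:=\Theta(\|\phi\|_1+\Theta)+(L^{-1}\|\phi\|_1+\eps^2L)\|\phi\|_1 .
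\]
We test \eqref{glob} with $\phi$. Since $K-\Pi$ is bounded on $L^2$, there is $C_1$ such that
\[
\frac12\frac{d}{dt}\|\phi\|_0^2+\|\phi\|_1^2\le C_1\sum_j\|\phi_j\|_{L^2}^2+C\mathcal B .
\]
Next, we test \eqref{loc} with $2Q\phi_j$. We have $\|Q\phi_j\|_{H^1}\le C\|\phi\|_0$, and $\|q\|_{-1}\|\phi\|_0\le C\mathcal B$ by \eqref{q} and \eqref{boot}. Lemma~\ref{lem:Q} yields
\[
\frac{d}{dt}\jp{Q\phi_j,\phi_j}+\|\phi_j\|_{L^2}^2\le C\mathcal B .
\]
Thus $\frac{d}{dt}\cE_1+\|\phi\|_1^2\le C\mathcal B$, and Young's inequality gives \eqref{E1}.
\end{proof}

The constant $C_2$ is not small. The smallness comes from the converse estimate.

\begin{prop}\label{prop:inh}
We have
\begin{equation}\label{E2}
\Lambda\tau\frac{d}{dt}\|\zeta\|_{L^2}^2+\Theta^2\le CL^{-1}\|\phi\|_1^2+C\eps^4L^4 .
\end{equation}
\end{prop}

\begin{proof}
We call a quantity \emph{admissible} if its modulus is at most
\[
C\big(L^{-1/2}(\|\phi\|_1+\Theta)+\eps^2L^2\big)\Theta .
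\]
By Young's inequality, it is enough to show that $\frac{\Lambda\tau}2\frac{d}{dt}\|\zeta\|_{L^2}^2+\Theta^2$ is admissible. We test \eqref{psi} with $\Lambda\zeta$. By Proposition~\ref{prop:ansatz} and \eqref{cap}, the last two terms of \eqref{psi} contribute at most $CL^2(\eps\|\phi\|_0+\eps^2)\Theta$, which is admissible.

\step{1 (Case (GS))} The reaction term in \eqref{psi} is $-\eps^{-2}(\cN_0+\cN_1+v^2\zeta)$, and the contribution of $v^2\zeta$ is part of $\Theta^2$. It remains to estimate
\begin{equation}\label{rest}
\Big[\int_M\nabla\xi\cdot\nabla\zeta+(\cN_0,\zeta)_0\Big]+(\cN_1,\zeta)_0+\mu\int_M\xi\zeta+\tau\int_M\zeta\,\partial_t\xi .
\end{equation}
The second term is admissible by Lemma~\ref{lem:N}. So is the third, since $\|\xi\|_{L^2}\le C\eps^{1/2}\|\phi\|_0$ and $\|\zeta\|_{L^2}\le CL^{1/2}\Theta$.

In the bracket, replacing the metric by the Euclidean one costs $O(\eps\|\phi\|_0\Theta)$. Since $\Delta T\phi_j=K\phi_j$, an integration by parts gives
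\[
\int_{\R^2}\big(\nabla(\eta T\phi_j)\cdot\nabla\zeta+\eta\zeta K\phi_j\big)
=\int_{\R^2}T\phi_j\,\nabla\eta\cdot\nabla\zeta-\int_{\R^2}\zeta\,\nabla\eta\cdot\nabla T\phi_j .
\]
By Lemma~\ref{lem:newton} and \eqref{eta}, the first integral on the right is $O(L^{-1/2}\|\phi\|_0\Theta)$. Summing \eqref{log1} over $O(L)$ dyadic radii gives $\|\zeta\nabla\eta\|_{L^2}\le C\|\zeta\|_*$. By Lemma~\ref{lem:newton} with $R=\eps^{-1/4}$, the second integral is therefore $O(\eps^{1/4}\|\phi\|_0\Theta)$.

For the last term of \eqref{rest}, we have
\[
\partial_t\xi=\sum_j\big(\eta\,T\partial_t\phi_j+\partial_ty_j\cdot\nabla(\eta T\phi_j)\big)(y_j),\qquad|\partial_ty_j|\le C .
\]
The operator $T$ is bounded from $H^{-1}$ to $X$, so \eqref{log1} with $R=\eps^{-1/2}$ gives $\|\partial_t\xi\|_{L^2(M)}\le C(\eps L)^{1/2}J$. By \eqref{J},
\[
\Big|\int_M\zeta\,\partial_t\xi\Big|\le C\eps^{1/2}L\,(\|\phi\|_1+\Theta+\eps^2L)\,\Theta,
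\]
which is admissible.

\step{2 (Case (GM))} The reaction term in \eqref{psi} is $\kappa\eps^{-2}(2v_\ab\phi+\phi^2)$. Its linear part cancels $(\Delta-\mu)\xi$, so it remains to estimate
\[
L\kappa\,(\phi^2,\zeta)_0-L\tau\int_M\zeta\,\partial_t\xi .
\]
By \eqref{prod} and \eqref{boot}, the first term is $O(L^{-3/2}\|\phi\|_1\Theta)$. For the second, let $z:=(\mu-\Delta)^{-1}\zeta$. By elliptic regularity, $\|z\|_{L^\infty}+\|\nabla z\|_{L^2}\le C\|\zeta\|_{L^2}$, and hence $\|v_\ab z\|_1\le C\|\zeta\|_{L^2}$. Also, $\partial_tv_\ab=O(\omega^\infty)$. Therefore
\[
L\Big|\int_M\zeta\,\partial_t\xi\Big|=2L\kappa\,\big|(\partial_t\phi,v_\ab z)_0+(\phi\,\partial_tv_\ab,z)_0\big|\le CJ\|\zeta\|_{L^2}.
\]
In this case $\|\zeta\|_{L^2}\le CL^{-1/2}\Theta$, so the right-hand side is admissible by \eqref{J}.
\end{proof}

\subsection{Spot dynamics: Proof of Theorem \ref{thm}}\label{sec:proof}

The last assertion of the theorem is Lemma~\ref{lem:core}(iv). We prove the others in four steps.

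\step{1 (Decay of the error)} Let $\cE:=\cE_1+(C_2+1)\Lambda\tau\|\zeta\|_{L^2}^2$. For $L$ large, \eqref{E1} and \eqref{E2} give
\begin{equation}\label{E}
\frac{d}{dt}\cE+\frac14\|\phi\|_1^2+\Theta^2\le C\eps^4L^4\qquad\text{on }(0,t^*).
\end{equation}
In both cases $\Lambda\|\zeta\|_{L^2}^2\le CL\Theta^2$, so $\cE\le CL(\|\phi\|_1^2+\Theta^2)$. The function $\cE$ is continuous at $t=0$, and $\cE(0)\le CL(\delta+\eps)^2$. Gr\"onwall's lemma and \eqref{xi} yield
\begin{equation}\label{decay}
\|\phi\|_0+\|\zeta\|_{L^2}+\|\psi\|_{L^2}\le C\cE^{1/2}\le CE(t)\le\tfrac12L^{-2}\qquad\text{on }[0,t^*).
\end{equation}
By \eqref{Dans} and \eqref{ode}, the estimates \eqref{main} hold on $[0,t^*)$.

\step{2 (Confinement)} By Sard's theorem, $W$ has a regular value $e_2\in(W(\ab^0),W(\ab^0)+1)$, as close to $W(\ab^0)$ as we wish. By compactness there are $e_1\in(W(\ab^0),e_2)$ and $c_1>0$ such that $|\nabla W|\ge c_1$ on $\{e_1\le W\le e_2\}$. While $\ab(t)$ is in this set, \eqref{FW} and \eqref{main} give
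\[
\frac{d}{dt}W(\ab(t))\le-\lambda_\eps(c_1^2-C/L)+C\eps E(t)\le C\eps L^{1/2}(\delta+\eps)e^{-ct/L}
\]
for small $\eps$, because $\eps^3L^3=o(\lambda_\eps)$. The integral of the right-hand side over $(0,\infty)$ is $O(\eps)$. Hence $W(\ab(t))$ cannot rise from $e_1$ to $e_2$, and
\begin{equation}\label{conf}
W(\ab(t))<e_2\qquad\text{on }[0,t^*).
\end{equation}
By \eqref{decay} and \eqref{conf}, neither inequality in \eqref{boot} can become an equality. Thus $t^*=t_{\max}$.

\step{3 (Global existence)} Suppose that $t_{\max}<\infty$. Then $f(u)$ is bounded on $M\times(0,t_{\max})$. In case (GM) this is \eqref{lower}. In case (GS) it follows from the maximum principle for
\[
\tau\partial_tu-\Delta u+(\mu+\eps^{-2}v^2)u=A_\eps .
\]
By \eqref{E} and \eqref{lady}, $v\in L^4(M\times(0,t_{\max}))$. So $v$ solves a linear heat equation whose potential $f(u)v$ is in $L^4$. Duhamel's formula and the bound $\|e^{t\Delta}\|_{L^4\to L^\infty}\le Ct^{-1/4}$, applied on short intervals, show that $v$ is bounded. Then $u$ is bounded as well, a contradiction. Hence \eqref{main} holds for all $t\ge0$.

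\step{4 (The limit flow)} Since $e_2$ is arbitrarily close to $W(\ab^0)$, \eqref{conf} shows that $\sup_tW(\ab(t))\to W(\ab^0)$. By \eqref{main}, the curve $\tilde\ab(s):=\ab(s/\lambda_\eps)$ satisfies
\[
\int_0^s\big|\tilde\ab'-\eps^2\lambda_\eps^{-1}F(\tilde\ab)\big|\le C(1+s)\,\eps L^4 .
\]
By \eqref{FW}, $\eps^2\lambda_\eps^{-1}F\to-\nabla W$ uniformly on $\cK$. Since $\nabla W$ is smooth, Gr\"onwall's lemma gives the locally uniform convergence of $\tilde\ab$ to the solution of \eqref{gf}. \qed

\appendix
\section{Proof of Lemma~\ref{lem:core}}\label{app}

Let $L_0:=\Delta-1+2w$. We use two classical facts, due to Kwong \cite{Kwong} and Weinstein \cite{Weinstein}. The kernel of $L_0$ is spanned by $\partial_1w,\partial_2w$, and
\begin{equation}\label{coerc}
\jp{L_0\phi,\phi}\le-c\|\phi\|_{H^1}^2\qquad\text{if }\phi\perp w,\ \partial_1w,\ \partial_2w .
\end{equation}
The equation for $w$ and Pohozaev's identity give $\int(\partial_iw)^2=\frac16\int w^3$. Hence
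\begin{equation}\label{poho}
\jp{w^2y_i,\partial_iw}=-\frac13\int w^3=-2\int(\partial_iw)^2 .
\end{equation}

\step{1 (Proof of (i))} The operator $\cL_w:=\Delta-1+K_w$ vanishes on $\partial_1w,\partial_2w$, and its range is orthogonal to these functions. Let $\phi\perp\partial_1w,\partial_2w$, and write $\phi=sw+\phi'$ with $\phi'\perp w$. Since $L_0w=w^2$,
\[
\jp{\cL_w\phi,\phi}=\jp{L_0\phi,\phi}-2s\jp{w^2,\phi}=\jp{L_0\phi',\phi'}-s^2\int w^3\le-c\|\phi\|_{H^1}^2
\]
by \eqref{coerc}. So the spectrum of $\cL_w$ on this invariant subspace lies in $\{\operatorname{Re}\lambda\le-c\}$.

\step{2 (The families of cores)} Let $\mathcal C$ be the Banach space of radial $V$ with $\jp y^4V\in H^2$. We express $U$ in terms of $V\in\mathcal C$ and of the parameters, and we solve
\begin{equation}\label{fix}
V-(1-\Delta)^{-1}\big(f(U)V^2\big)=0
\end{equation}
by the implicit function theorem. In case (GM), $U$ is the radial solution of $\Delta U=-\kappa V^2$ with $U(0)=\alpha$. In case (GS), for $V\ne0$,
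\begin{equation}\label{US}
U=S\big(\ell+\cG(\Delta\ell-V^2\ell)\big).
\end{equation}
In both cases $U$ grows at most logarithmically, so the left-hand side of \eqref{fix} is a smooth map into $\mathcal C$. Its derivative in $V$ is a compact perturbation of the identity. In case (GM), at $(\alpha,\kappa,V)=(1,0,w)$, this derivative is $-(1-\Delta)^{-1}L_0$. In case (GS), it is $-(1-\Delta)^{-1}$ composed with \eqref{Lgs}. Neither operator has a radial function in its kernel, and we obtain the two families.

The operator $(1-\Delta)^{-1}$ gains two derivatives and preserves polynomial weights, while $V^2$ decays twice as fast as $V$. Iterating \eqref{fix} shows that $V$ is a Schwartz function. Differentiating \eqref{fix} gives the same for the derivatives of $V$ in the parameters, locally uniformly. The statements on $U$, $S$ and $\chi$ follow by integrating the radial equation for $U$. In case (GS), the maximum principle gives $U>0$, and then $V>0$ by \eqref{fix}.

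\step{3 (The problem \eqref{corr})} In case (GS), the operator \eqref{Lgs} depends smoothly on $S$ through a bounded perturbation, and $\partial_1V,\partial_2V$ always lie in its kernel. It is therefore stable for $S$ near $\sigma$. Call it $\cL_S$, and let $\Pi_S$ be its Riesz projection at $0$. Let $Y_i:=y_i-\cG(V^2y_i)$. By $O(2)$-symmetry, there is a number $\gamma$ such that
\begin{equation}\label{gamma}
\Pi_S(V^2Y_i)=-\gamma\,\partial_iV\qquad(i=1,2).
\end{equation}
Then
\[
\Phi_i:=-(\cL_S-\Pi_S)^{-1}(V^2Y_i+\gamma\,\partial_iV),\qquad Z_i:=Y_i-y_i+T\Phi_i
\]
are the components of a solution of \eqref{corr}, and \eqref{gamma} is necessary for solvability.

In case (GM), we look for $\Phi_i$ among the radial multiples of $y_i$, and we let $Z_i$ be the Newtonian potential of $-2\kappa V\Phi_i$. At $(\alpha,\kappa)=(1,0)$, the problem reads
\[
L_0\Phi_i+\gamma\,\partial_iw=w^2y_i .
\]
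Within this symmetry class, the left-hand side is an isomorphism from $\{(\Phi_i,\gamma)\in H^2\times\R:\Phi_i\perp\partial_iw\}$ onto $L^2$. This persists for nearby parameters. Testing with $\partial_iw$ and using \eqref{poho} gives $\gamma=-2$ at $(1,0)$.

In both cases, the iteration of Step~2 shows that $\Phi_i$ is a Schwartz function. Then $\Delta Z_i$ is an odd Schwartz function, and $Z_i$ is its Newtonian potential by Lemma~\ref{lem:newton}. This gives the decay of $Z$. All these constructions are smooth in the parameters, so (ii) and (iii) are proved.

\step{4 (Proof of (iv))} We write $V=\sigma\tilde V$, $U=\tilde U/\sigma$ and $k=\sigma^2$. Then \eqref{fix} keeps its form, and \eqref{US} with $S=\sigma$ becomes
\[
\tilde U=k\ell+\cG_k(\Delta\ell-k\tilde V^2\ell),\qquad\cG_k:=k(-\Delta+k\tilde V^2)^{-1}.
\]
Let $X_0:=\{z\in X:\int_{B_1}z=0\}$. For $g\in X'$, the function $\psi=\cG_kg$ is characterized by
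\[
\int\tilde V^2\psi=g(1),\qquad\int\big(\nabla\psi\cdot\nabla z+k\tilde V^2\psi z\big)=k\,g(z)\quad\text{for all }z\in X_0 .
\]
This linear system is smooth in $(k,\tilde V)$ and remains invertible at $k=0$. So $\cG_k$ extends smoothly to $k=0$, where $\cG_0g$ is the constant $g(1)/\int\tilde V^2$.

At $k=0$ we thus have $\tilde U=2\pi/\int\tilde V^2$, and \eqref{fix} has the solution $\tilde V=w/\beta$, $\tilde U=\beta$. The derivative of \eqref{fix} at this point is $-(1-\Delta)^{-1}\cL_w$, which is invertible on $\mathcal C$ by Step~1. We obtain a branch of cores, smooth in $k$ up to $k=0$. Along it, the operator \eqref{Lgs} is
\[
\phi\mapsto\Delta\phi-\phi+2\tilde U\tilde V\phi-\tilde V^2\cG_k(2\tilde U\tilde V\phi).
\]
It differs from $\cL_w$ by an operator of norm $O(k)$ on $L^2$, and $\partial_1\tilde V,\partial_2\tilde V$ lie in its kernel. Hence it is stable for small $k$.

Finally, $Y_i=y_i-\cG_k(\tilde V^2y_i)$, and $\cG_0(\tilde V^2y_i)=0$ by symmetry. By Step~1, the Riesz projection of $\cL_w$ is orthogonal. So \eqref{gamma} and \eqref{poho} give
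\[
\frac{\gamma_0}{\sigma}=-\frac{\jp{w^2y_i,\partial_iw}}{\beta\int(\partial_iw)^2}+O(k)=\frac2\beta+O(\sigma^2).
\]
This proves (iv). \qed

\end{document}
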